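\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\R{\mathbb R}
\def\e{\varepsilon}
\def\la{\lambda}
\def\f{\varphi}
\def\n{\nabla}
\def\1{\mathbf 1}
\def\HF{{\rm HF}}
\def\tr{\operatorname{tr}}
\def\Re{\operatorname{Re}}
\def\bL{\mathbf L}
\def\bD{\mathbf D}
\def\bR{\mathbf R}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\sub#1{\par\bigskip\noindent{\bf #1}\par\smallskip}

\title{Sharp Estimates for the Correlation Energy of Heavy Atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\footnotesize
{\bf Abstract:} We study the difference between the Hartree--Fock energy and the
ground state energy of a neutral atom with large nuclear charge $Z$. We prove that it
lies between two positive multiples of $Z\log Z$. Earlier upper bounds were of order
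$Z^{5/3-\delta}$ with a small $\delta>0$. The proof relates the error to the states of
the Hartree--Fock operator in thin shells around the Fermi level, and estimates these
states by phase space volumes.
\par\smallskip
{\bf Mathematics Subject Classification (2020):} 81V45, 35P20, 81V70
\par\smallskip
{\bf Keywords:} correlation energy, Hartree--Fock theory, semiclassical estimates,
Fermi level\par}

\section{Introduction}

Let $Z$ be a positive integer. A neutral atom of nuclear charge $Z$ is described by
\[
H=\sum_{1\le i\le Z}\Bigl(-\frac12\Delta_i-\frac Z{|x_i|}\Bigr)
+\sum_{1\le i<j\le Z}\frac1{|x_i-x_j|} \tag{1.1}
\]
acting in $\bigwedge^ZL^2(\R^3;\mathbb C^2)$. Let $E(Z)$ be the bottom of its spectrum
and let $E_\HF(Z)$ be the infimum of $\langle\Psi,H\Psi\rangle$ over all normalized
Slater determinants. Up to its sign, $E_\HF(Z)-E(Z)$ is the correlation energy, and one
would like to know how fast it grows. The formula of M.~Gell-Mann and K.~Brueckner [11]
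for the dense electron gas suggests
\[
E_\HF(Z)-E(Z)\sim\frac{2(1-\log2)}{3\pi^2}\,Z\log Z\qquad\text{as }Z\to\infty. \tag{1.2}
\]
A formal derivation was given by H.~Kunz and R.~Rueedi [15], and numerical evidence can
be found in [4]. To our knowledge even the order of magnitude in (1.2) has remained
open. The following methods are the closest to this question.

\smallskip
-- Semiclassical analysis of the Thomas--Fermi potential. E.~Lieb and B.~Simon [17]
found the leading term of $E(Z)$, of order $Z^{7/3}$. C.~Fefferman and L.~Seco [9]
continued the expansion up to and including the term of order $Z^{5/3}$.

\smallskip
-- Correlation inequalities. V.~Bach [1] proved
\[
E_\HF(Z)-E(Z)=O(Z^{5/3-\delta})\qquad\text{for }\delta<2/21. \tag{1.3}
\]
The method was developed further in [2] and by G.~M.~Graf and J.~P.~Solovej [13].
All upper bounds known to us have the form (1.3) with a small $\delta$.

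\smallskip
-- Analysis of particle--hole pairs. For fermions on a torus in the mean-field regime,
the correlation energy was studied by C.~Hainzl, M.~Porta and F.~Rexze [14]. It was
computed in [3] for regular interactions, and by M.~Christiansen, C.~Hainzl and
P.~T.~Nam [6, 7] for the Coulomb interaction. These works rely on translation invariance
and on the fact that the Hartree--Fock orbitals are plane waves.

\smallskip
-- Estimates by volumes of thin shells. For one-particle operators with non-smooth
coefficients and a semiclassical parameter $h$, L.~Zielinski [24] bounded the Weyl
remainder at a degenerate level by the volumes of energy shells of width $h$ near that
level. He divides the phase space into a region treated by integrations by parts and a
region which is estimated by its volume alone.

\smallskip
We carry the last idea over to the many-body problem. On the Thomas--Fermi scale
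$h=Z^{-1/3}$, and the shell of width $h$ consists of the states whose energy is within
$Z$ of the Fermi level. We know nothing about the spacing of the Hartree--Fock
eigenvalues there, so we give up all control inside the shell and pay for it by its
volume. The exchange energy carried by the shell turns out to be $O(Z\log Z)$, and
outside the shell the one-particle energy controls the interaction. The theorems of [24]
do not apply directly, because our operator is singular and non-local and its Fermi
level is close to the essential spectrum. We prove local shell estimates by integrating
by parts in the equation, with a width adapted to the distance from the nucleus.

\bigskip
By [16] there is a Slater determinant $\Psi_0$ with energy $E_\HF(Z)$, and we fix one.
Let $P$ be the projector onto its $Z$ orbitals, $Q=1-P$, and let $\rho$ be its density.
We set
\[
V=\rho*|x|^{-1},\qquad \f=Z|x|^{-1}-V,\qquad K(x,y)=P(x,y)\,|x-y|^{-1}. \tag{1.4}
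\]
The orbitals are eigenfunctions for the $Z$ lowest eigenvalues of the operator
$-\frac12\Delta-\f-K$, which has domain $H^2$ (cf.\ [16]). Let $\mu\le0$ be the largest
of these eigenvalues and put
\[
W=\f+\mu,\qquad A=-\tfrac12\Delta-W-K. \tag{1.5}
\]
Then $P$ commutes with $A$ and $AP\le0\le AQ$. Our main result is

\begin{thm} There are constants $c,C,Z_0>0$ such that for every integer $Z\ge Z_0$
\[
c\,Z\log Z\le E_\HF(Z)-E(Z)\le C\,Z\log Z. \tag{1.6}
\]
\end{thm}

The second inequality is contained in

\begin{thm} Let $Z\ge Z_0$. Let $\Psi$ be a normalized vector in the form domain of $H$,
let $\gamma$ be its one-particle density matrix and $T=\tr A(\gamma-P)$. Then $T\ge0$ and
\[
\langle\Psi,H\Psi\rangle\ge E_\HF(Z)+\tfrac12T-C\,Z\log Z. \tag{1.7}
\]
\end{thm}

{\it Remark.} Theorem 1.1 determines the order in (1.2), but we do not obtain the
coefficient. We treat only neutral atoms, because we use the estimate of $\f$ proved by
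J.~P.~Solovej [23].

\smallskip
{\it Plan of the proof.} In Section 2 we state the properties of $A$ and write the
interaction as an integral over balls. This reduces Theorem 1.2 to Proposition 2.3.
The shell estimates are proved in Section 3. They use an identity of C.~Morawetz [19];
related estimates appear in [20] and, for Lipschitz metrics, in [22]. Deriving
commutator bounds from shell estimates is an idea used in [10, 5].

Section 4 contains the many-body inequalities for one ball. The control of pair
operators by the excitation energy comes from [14], and decompositions according to the
distance from the Fermi surface have been used for the dilute gas (cf.\ [12]).
In Section 5 we integrate over the balls. In Section 6 we prove the first inequality in
(1.6) by means of a trial state. Section 7 contains the proof of Lemma 2.1.

\section{Mean-field problem}

\sub{2.1 Description of the local scales}
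From now on $Z$ is large and $c,C$ denote positive constants independent of $Z$. We
write $\|\cdot\|_2$ for the Hilbert--Schmidt norm, $\rho_Y$ for the density of an
operator $Y$, and $|Y(x,y)|$ for the Hilbert--Schmidt norm of its $2\times2$ kernel.
The local length and momentum are
\[
\ell(x)=\min\{1,\max\{|x|,1/Z\}\},\qquad p(x)=\min\{(Z/\ell)^{1/2},\ell^{-2}\}.
\]
We also set
\[
\theta=(p\ell^2)^{1/3}=\min\{1,Z^{1/3}\ell\}^{1/2},\qquad \eta=\theta p/\ell .
\]
The function $\eta$ will be the local width of the shell. We have
\[
1\le p\ell\le Z^{1/3},\qquad p^2\ell\le Z,\qquad \ell^{1/2}\le\theta\le1. \tag{2.1}
\]
Since $\ell$ is $1$-Lipschitz, all these functions vary by bounded factors on
$B(x,\ell(x)/2)$. When we work near a point, they are evaluated at that point.
In Section 7 we prove

\begin{lem} {\rm (a)} One has $\tr(-\Delta P)\le CZ^{7/3}$, $|\mu|\le C$ and
$0\le V\le CZ^{4/3}$. Moreover $|x||\n V|\le CZ^{4/3}$ for $|x|\le Z^{-1/3}$.

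{\rm (b)} One has $|W|+\ell|\n W|\le Cp^2$ for $|x|\ge2/Z$, and $W\ge cp^2$ for
$1/Z\le|x|\le c$.

{\rm (c)} If $\la\ge p(x)^2$, the density of $\1(A\le\la)$ at $x$ is at most
$C\la^{3/2}$. In particular $\rho\le Cp^3$. Moreover $\int_{|x|>t}\rho\le Ct^{-3}$ for
$0<t\le1$.

{\rm (d)} One has $\|K\|\le CZ$, $\|K\1_{B(x,\ell/4)}\|\le Cp(x)$ and
\[
\int|P(x,y)|^2|x-y|^{-m}dy\le Cp(x)^m\rho(x)\qquad(m=1,2). \tag{2.2}
\]
\end{lem}

\sub{2.2 Partition of the space}
For integers $0\le n\le\log_2Z$ let
$\Omega_n=\{|x|\le2:\ 2^{-n-2}\le\ell(x)\le2^{-n+1}\}$. These sets have bounded overlap,
cover $B(0,2)$, and $\Omega_n\subset\{|x|\le2^{2-n}\}$. We choose a partition of unity
$1=\zeta_\infty+\sum_n\zeta_n$ with $\zeta_n\in C_0^\infty(\Omega_n)$,
$|\n\zeta_n|\le C2^n$ and $\zeta_\infty=0$ on $B(0,1)$. In sums over $n$ the weights are
evaluated at $\ell=2^{-n}$. Summing geometric series on both sides of $\ell=Z^{-1/3}$ we get
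\[
\sum_np^2\ell\,\theta^a\le C_aZ\quad(a>0),\qquad \sum_n(p\ell)^{-1/2}\le C,\qquad
\sum_{2^{-n}\le t}p\ell\le C\min\{Zt,Z^{2/3}\}^{1/2}. \tag{2.3}
\]

\sub{2.3 Decomposition of the interaction}
Fix a radial function $\chi_0\in C_0^\infty(B(0,1))$ with $0\le\chi_0\le1$,
$\chi_0\not\equiv0$. For $z\in\R^3$ and $r>0$ we abbreviate
$\chi(x)=\chi_0((x-z)/r)$ and $B=B(z,r)$. By scaling and Euclidean invariance there is
$c_0>0$ such that
\[
|x-y|^{-1}=\int\chi(x)\chi(y)\,d\nu,\qquad d\nu=c_0\,r^{-5}dr\,dz \tag{2.4}
\]
(this is the representation of C.~Fefferman and R.~de la Llave [8]).

Let $\Psi$, $\gamma$, $T$ be as in Theorem 1.2 and let $\langle\cdot\rangle$ denote the
expectation in $\Psi$. We write $d\Gamma(Y)=\sum_iY_i$ and set
\[
S=Q-P,\qquad G=Q\gamma Q+P(1-\gamma)P .
\]
Since $0\le\gamma\le1$ and $G=\gamma-\gamma P-P\gamma+P$, we have
\[
(\gamma-P)^2\le G\le1,\qquad \tr G\le2Z,\qquad T=\tr|A|G\ge0. \tag{2.5}
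\]
Finally let $F=d\Gamma(\chi)-\tr P\chi$ and
\[
w=w(z,r)=\langle F^2\rangle-\tr\gamma\chi S\chi-\tr P\chi P\chi. \tag{2.6}
\]

\begin{lem} One has $\langle H\rangle=E_\HF(Z)+T+\frac12\int w\,d\nu$.
\end{lem}
{\bf Proof.} With $t=\tr P\chi$ we can write
\[
w=\bigl\langle d\Gamma(\chi)^2-d\Gamma(\chi^2)\bigr\rangle+(t^2-\tr P\chi P\chi)
-2\tr\gamma(t\chi-\chi P\chi). \tag{2.7}
\]
Let $I(\Psi)$ be the expectation of the electron repulsion in $\Psi$. By (2.4),
\[
\tfrac12\int w\,d\nu=I(\Psi)+I(\Psi_0)-\tr\gamma(V-K).
\]
Moreover $\langle H\rangle-E_\HF(Z)-T=I(\Psi)-I(\Psi_0)-\tr(V-K)(\gamma-P)$, because
$\tr\gamma=\tr P$. The two expressions agree since $\tr(V-K)P=2I(\Psi_0)$. $\triangle$

\bigskip
Theorem 1.2 follows from Lemma 2.2 and the next proposition with a small fixed $\e$.

\begin{prop} There is a constant $C$ and, for every $0<\e<1/10$, a constant $C_\e$, both
independent of $Z$ and $\Psi$, such that
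\[
\int w\,d\nu\ge-C\e^{1/2}T-C_\e(ZT)^{1/2}-C_\e Z\log Z. \tag{2.8}
\]
\end{prop}

\section{Thin energy shells}

\sub{3.1 Integrations by parts}
Let $\Pi(\la)=\1(|A|\le\la)$. Where $W$ is comparable to $p^2$, the shell
$\{\xi\in\R^3:|\frac12|\xi|^2-W|\le\la\}$ has volume $O(p\la+\la^{3/2})$. We show that
this volume bounds the density of $\Pi(\la)$ down to the width $\la=p/\ell$.

\begin{prop} {\rm (a)} For all $x\in\R^3$ and $\la>0$,
\[
\rho_{\Pi(\la)}(x)\le C\,(p^2/\ell+p\la+\la^{3/2}). \tag{3.1}
\]
{\rm (b)} There is $C_0$ such that if $p\ell\ge C_0$ at $z$ and $r\le\ell/10$, then
\[
\|\1_{B(z,r)}\Pi(2\eta)\|^2\le C\theta^{2/3}\,\frac r\ell\,\min\{1,pr\}^2. \tag{3.2}
\]
\end{prop}
{\bf Proof.} Lemma 2.1(c) gives (3.1) if $\la\ge p^2$ or $p\ell\le C_0$. So consider a
point $z$ with $p\ell\ge C_0$. Then $C_0^2/Z\le|z|=\ell\le1/C_0$, and for large $C_0$ we
have $cp^2\le W\le Cp^2$ and $|\n W|\le Cp^2/\ell$ on $B'=B(z,\ell/4)$.

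We use two standard facts. First, suppose that $(-\frac12\Delta-W)u=f$ and
$|W|\le Cq^2$ on an open set $O$, and that $O'\subset O$ is at distance at least $c/q$
from the complement of $O$. Multiplying by $\bar u$ times a squared cut-off gives
\[
\|\n u\|_{L^2(O')}\le C\bigl(q\|u\|_{L^2(O)}+q^{-1}\|f\|_{L^2(O)}\bigr). \tag{3.3}
\]
Second, if $v\in H^2$ has compact support, $g=(-\frac12\Delta-W)v$ and $a$ is real and
smooth, then integrations by parts give
\[
\Re\langle2\n a\cdot\n v+v\Delta a,\,g\rangle=
\int\Bigl(\n^2a(\n\bar v,\n v)-\tfrac14(\Delta^2a)|v|^2+(\n a\cdot\n W)|v|^2\Bigr).
\tag{3.4}
\]

Let $\la\le2p^2$ and let $u$ be a unit vector in the range of $\Pi(\la)$. Set
$f=Au+Ku$ and
\[
\beta=\|u\|_{L^2(B')},\qquad \phi=\|f\|_{L^2(B')}\le\la+Cp,\qquad M=p\beta+\phi/p .
\]
Let $v=\zeta u$, where $\zeta\in C_0^\infty(B(z,\ell/5))$ is a cut-off at scale $\ell$
equal to $1$ on $B(z,\ell/10)$. By (3.3), $\|\n v\|\le CM$ and $\|g\|\le\phi+CM/\ell$.
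We apply (3.4) with $a(y)=(r^2+|y-z|^2)^{1/2}$, for which
\[
|\n a|\le1,\qquad 0\le\Delta a\le3|y-z|^{-1},\qquad \n^2a\ge r^2a^{-3},\qquad
\Delta^2a=-15r^4a^{-7}.
\]
By Hardy's inequality the left side of (3.4) is at most $8\|\n v\|\|g\|$. Hence for
every $r>0$
\[
\int_{B(z,r)}\bigl(r^{-1}|\n v|^2+r^{-3}|v|^2\bigr)\le C\,(M^2/\ell+M\phi). \tag{3.5}
\]
We have $M\le Cp$, so $r\to0$ gives $|u(z)|^2\le C(p^2/\ell+p\la)$. This proves (a).

Now let $\la=2\eta$, so that $\phi\le C\eta$ by (2.1). We claim that
\[
\beta\le C\theta^{1/3}. \tag{3.6}
\]
Let $\ell_*=\ell\theta^{-2/3}$. If $\ell_*<4\ell$, then $\theta>1/8$ and (3.6) is
trivial. Otherwise $\theta<1$, $\ell_*\le Z^{-1/3}$, and $p_*=(Z/\ell_*)^{1/2}$ satisfies
\[
p_*/\ell_*=\eta\ge Z,\qquad p_*\ell_*\ge1,\qquad p_*^2\ge Z^{4/3}.
\]
In particular $\|f\|\le2\eta+\|K\|\le C\eta$. Let $v_*=\zeta_*u$, where
$\zeta_*\in C_0^\infty(B(0,\ell_*))$ is a cut-off at scale $\ell_*$ equal to $1$ on
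$B(0,\ell_*/2)$. By (3.3) on an annulus, $g_*=(-\frac12\Delta-W)v_*$ satisfies
$\|g_*\|\le C\eta$. From (3.4) with $a=|y|^2/2$ we subtract the identity
\[
\Re\langle v_*,g_*\rangle=\tfrac12\|\n v_*\|^2-\int W|v_*|^2 \tag{3.7}
\]
and obtain
\[
2\Re\langle y\cdot\n v_*+v_*,\,g_*\rangle=\tfrac12\|\n v_*\|^2+\int(W+y\cdot\n W)|v_*|^2 .
\]
The nuclear potential cancels in $W+y\cdot\n W$, which is therefore $O(Z^{4/3})$ by
Lemma 2.1(a). Since $\|v_*\|\le C\ell_*\|\n v_*\|$, we get
$\|\n v_*\|^2\le C(Z^{4/3}+\ell_*^2\eta^2)\le Cp_*^2$. Now (3.7) gives
$\int Z|y|^{-1}|v_*|^2\le Cp_*^2=CZ/\ell_*$. Thus $\beta^2\le C\ell/\ell_*$, which is (3.6).

It follows that $M\le Cp\theta^{1/3}$ and $\|g\|\le C\theta^{1/3}p/\ell$. The right side
of (3.5) is then at most $C\theta^{2/3}p^2/\ell$, which proves (3.2) for $r\le1/p$.
For $r\ge1/p$ we multiply the equation for $v$ by $\bar v$ times a squared cut-off
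supported in $B(z,2r)$. Using $W\ge cp^2$ and (3.5) we find
\[
p^2\int_{B(z,r)}|v|^2\le C\int_{B(z,2r)}\bigl(|\n v|^2+r^{-2}|v|^2\bigr)+Cp^{-2}\|g\|^2
\le C\theta^{2/3}p^2r/\ell.\quad\triangle
\]

\begin{lem} Let $1/p\le r\le\ell/10$ at $z$. Let $X$ be an orthogonal projector commuting
with $A$ such that $AX\le2p^2X$. Assume that $\rho_X\le d$ on $B(z,2r)$, where $d\ge p$.
Then $\|\1_B\n X\|_2^2\le Cp^2r^3d$.
\end{lem}
{\bf Proof.} Let $\zeta\in C_0^\infty(B(z,2r))$ be a cut-off at scale $r$ equal to $1$ on
$B$. For $u$ in the range of $X$,
\[
\tfrac12\|\n(\zeta u)\|^2=\tfrac12\|u\n\zeta\|^2+\Re\langle\zeta u,\zeta(A+W+K)u\rangle .
\]
We sum over an orthonormal basis of this range. The terms without $K$ give at most
$Cp^2r^3d$. By (2.2) the term with $K$ gives at most
$\|\zeta X\|_2\|\zeta K\|_2\le C(r^3d)^{1/2}(r^3p^5)^{1/2}\le Cp^2r^3d$. $\triangle$

\sub{3.2 Excitations created by a potential}
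Let $\mathcal K$ be the Hilbert space of Hilbert--Schmidt operators $Y=QYP$, and let
$\cL\ge0$ be the operator in $\mathcal K$ given by $\cL Y=AY-YA=|A|Y+Y|A|$.
For a function $f$ we write $R_f=QfP$.

\begin{lem} Let $f\in C_0^\infty(\R^3)$ be real. Assume that its support has diameter at
most $C_1\ell(z)$ and that $C_1^{-1}\le\ell/\ell(z)\le C_1$ on this support. Then, with
$p=p(z)$ and $C$ depending on $C_1$,
\[
\langle R_f,\cL R_f\rangle\le Cp^3\|\n f\|^2,\qquad \|R_f\|_2^2\le Cp^2\|f\|\,\|\n f\|.
\tag{3.8}
\]
\end{lem}
{\bf Proof.} Cyclicity of the trace gives the $f$-sum rule
\[
2\langle R_f,\cL R_f\rangle=\tr P[f,[A,f]]=\int\rho|\n f|^2
+\iint(f(x)-f(y))^2\frac{|P(x,y)|^2}{|x-y|}\,dx\,dy .
\]
By (2.2) the double integral is at most $Cp^4\|f\|^2$. Since $\|f\|\le C\ell\|\n f\|$
and $p\ell^2\le1$, the first estimate follows. By (3.1) and $\rho\le Cp^3$,
\[
\rho_{P\Pi(\la)}\le C(p^2/\ell+p\la)\qquad\text{for all }\la>0. \tag{3.9}
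\]
It remains to take $\la=p\|\n f\|/\|f\|\ge cp/\ell$ in the inequality
\[
\|R_f\|_2^2\le\|fP\Pi(\la)\|_2^2+\la^{-1}\langle R_f,\cL R_f\rangle.\quad\triangle
\]

\begin{lem} {\rm (a)} For all $f\in C_0^\infty(\R^3)$ one has
$\|R_f\|_2^2\le CZ\log Z\,\|\n f\|^2$.

{\rm (b)} For $0<\e<1$ one has
$\int_{r\ge\e\ell(z)}\|R_\chi\|_2^2\,d\nu\le C_\e Z\log Z$.
\end{lem}
{\bf Proof.} (a) We may assume that $f$ is real. Lemma 3.3 gives
\[
\|R_{\zeta_nf}\|_2^2\le Cp^2\ell\|\n(\zeta_nf)\|^2\le CZ\|\n(\zeta_nf)\|^2,
\]
and $\sum_n\|\n(\zeta_nf)\|^2\le C\|\n f\|^2$ by Hardy's inequality. On $\{|x|\ge1\}$ the
density $\rho$ is bounded in $L^1\cap L^\infty$. Hence
$\|R_{\zeta_\infty f}\|_2^2\le\int_{|x|\ge1}\rho f^2\le C\|\n f\|^2$ by Sobolev's
inequality. We add these $O(\log Z)$ pieces.

(b) Since $\|R_\chi\|_2^2\le\int\chi^2\rho$, the radii $r\ge\e$ contribute at most
$C_\e Z$. If $\e\ell(z)\le r<\e$, then $|z|\le r/\e$, $r\ge\e/Z$, and $\ell\le2r/\e$ on
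$B$. So $\zeta_n\chi\ne0$ implies $2^{-n}\le8r/\e$ and $|\n(\zeta_n\chi)|\le C_\e2^n$.
Lemma 3.3 gives $\|R_{\zeta_n\chi}\|_2\le C_\e p\ell$, while
$\|R_{\zeta_\infty\chi}\|_2\le C$. By (2.3), $\|R_\chi\|_2^2\le C_\e\min\{Zr,Z^{2/3}\}$.
These balls therefore contribute at most
\[
C_\e\int_{\e/Z}^\infty\min\{Zr,Z^{2/3}\}\,r^{-2}dr\le C_\e Z\log Z.\quad\triangle
\]

\section{Estimates for a single ball}

In this section $z$ and $r$ are fixed. We begin with two rough bounds.

\begin{lem} {\rm (a)} One has $-w\le C(\|R_\chi\|_2^2+\tr G\chi^2)$.

{\rm (b)} One has $-w\le2\,(\tr P\chi)(\tr\gamma\chi)$.
\end{lem}
{\bf Proof.} (a) By (2.6), $-w\le\|R_\chi\|_2^2+\tr(\gamma-P)\chi S\chi$. Since
$S(\gamma-P)+(\gamma-P)S=2G$, the last trace equals
$\tr G\chi^2+\Re\tr(\gamma-P)\chi[S,\chi]$. We conclude using (2.5) and
$\|[S,\chi]\|_2^2=8\|R_\chi\|_2^2$.

(b) In (2.7) the first two terms are non-negative, and so is $\tr\gamma\chi P\chi$.
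$\triangle$

\bigskip
For the main bound we fix integers $j_0\le J$ and define
\[
\Pi_0=\Pi(2^{j_0}),\qquad \Pi_\pm=\1(\pm A>2^{j_0}),\qquad
\chi_{\alpha\beta}=\Pi_\alpha\chi\Pi_\beta\quad(\alpha,\beta\in\{-,0,+\}).
\]
Then $\chi=L+L^*+D$, where
\[
L=\chi_{-+}+\chi_{0+}+\chi_{-0},\qquad D=\chi_{--}+\chi_{00}+\chi_{++}.
\]
The operator $L$ lowers the energy. It is Hilbert--Schmidt because
$\chi(\Pi_-+\Pi_0)$ is, by Lemma 2.1(c). We split it according to the index which is
farther from the Fermi level. Let $\Theta_j^\pm=\1(2^{j-1}<\pm A\le2^j)$ and, for $j>j_0$,
\[
X_j^+=\begin{cases}\1(-2^j\le A\le2^{j_0})&\text{if }j\le J,\\
\1(A\le2^{j_0})&\text{if }j>J,\end{cases}\qquad
X_j^-=\1\bigl(-2^{j_0}\le A\le2^{\min\{j-1,J\}}\bigr),
\]
\[
L_j^+=X_j^+\chi\Theta_j^+,\qquad L_j^-=\Theta_j^-\chi X_j^-,\qquad L_j=L_j^++L_j^-.
\]
The block $\Theta_i^-\chi\Theta_j^+$ belongs to $L_j^+$ if $i\le j$ or $j>J$, and to
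$L_i^-$ otherwise. Hence $L=\sum_{j>j_0}L_j$, and the sum is orthogonal in the
Hilbert--Schmidt sense. Writing $L_{\le j}=\sum_{i\le j}L_i$, we set
\[
b_j=\|d\Gamma(L_j^+)\Psi\|+\|L_j^+\gamma^{1/2}\|_2+\|d\Gamma(L_j^-)\Psi\|
+\|(1-\gamma)^{1/2}L_j^-\|_2,\qquad b=\sum_{j>j_0}b_j,
\]
\[
s_j=\|L_{\le j}\|_2,\qquad \cN=\tr G(\chi_{++}+\chi_{--}),\qquad
m=\tr\chi(\Pi_-+\Pi_0),\qquad \bar m=\min\{1,m\}.
\]

\begin{lem} For every $0<\delta\le1$,
\[
-w\le C\Bigl(\delta^{-1}b^2+\sum_{j>j_0}b_js_j+(\delta+\bar m)\cN+\|\chi_{00}\|_2^2\Bigr).
\tag{4.1}
\]
\end{lem}
{\bf Proof.} Let $\bL=d\Gamma(L)$ and $\bD=d\Gamma(D)-\tr P\chi$, so that
$F=\bL+\bL^*+\bD$. We commute $\bL$ to the right and $\bL^*$ to the left, using
$[d\Gamma(Y),d\Gamma(Y')]=d\Gamma([Y,Y'])$. This gives
\[
w=\|\bD\Psi\|^2+4\Re\langle\bD\Psi,\bL\Psi\rangle+2\|\bL\Psi\|^2+2\Re\langle\bL^2\rangle
+\tr\gamma Y-\tr P\chi P\chi, \tag{4.2}
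\]
where $Y=[L,L^*]+[L,D]+[D,L^*]-\chi S\chi$. We sort the products in $Y$ according to the
middle projector. We have $S\Pi_\pm=\pm\Pi_\pm$, $\chi\Pi_+=(L+D)\Pi_+$ and
$\chi\Pi_-=(L^*+D)\Pi_-$. Identifying $\pm$ with $\pm1$, we find
\[
Y=-\chi_{++}^2+\chi_{--}^2-\sum_{\alpha,\beta}\chi_{\alpha0}
\bigl(\operatorname{sgn}(\alpha+\beta)+S\bigr)\chi_{0\beta}. \tag{4.3}
\]
In particular
\[
\tr PY=\tr\chi_{--}^2+2\tr\chi_{-0}P\chi_{0-}-\tr P\chi_{00}S\chi_{00},
\]
whence $\tr PY-\tr P\chi P\chi=-\|Q\chi_{00}P\|_2^2\ge-\|\chi_{00}\|_2^2$.

Next we estimate $\tr(\gamma-P)Y$. Note that
$\Pi_\pm(\gamma-P)\Pi_\pm=\pm\Pi_\pm G\Pi_\pm$. Since $\|\chi_{--}\|\le\bar m$, the term
$\chi_{--}^2$ contributes at least $-\bar m\cN$. Since $\chi\Pi_0\chi\le\bar m\chi$, we
have $\tr\chi_{0\alpha}G\chi_{\alp0}\le\bar m\cN$ for $\alpha=\pm$. By (2.5) and the
Cauchy--Schwarz inequality, all terms of the sum in (4.3) other than
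$(\alpha,\beta)=(\mp,\pm)$ contribute $O(\bar m\cN+\|\chi_{00}\|_2^2)$. Using
$\|\bL\Psi\|\le b$ in (4.2), we arrive at
\begin{align*}
w\ge{}&(1-\delta)\|\bD\Psi\|^2-\tr\gamma\chi_{++}^2-4\delta^{-1}b^2
-C(\bar m\cN+\|\chi_{00}\|_2^2)\\
&-2|\langle\bL^2\r\rangle|-2|\tr\gamma\chi_{-0}S\chi_{0+}|. \tag{4.4}
\end{align*}

Write $\bD=\bD_++\bD'$ with $\bD_+=d\Gamma(\chi_{++})\ge0$. These operators commute,
$\bD'\ge-m$, and $\bD_+^2\ge d\Gamma(\chi_{++}^2)$. Hence
$\bD^2\ge d\Gamma(\chi_{++}^2)-2m\bD_+$. We use this bound if $m\le1$, and $\bD^2\ge0$
otherwise. In both cases
\[
(1-\delta)\|\bD\Psi\|^2-\tr\gamma\chi_{++}^2\ge-(\delta+2\bar m)\cN .
\]

It remains to treat the second line of (4.4). With $\bL_j=d\Gamma(L_j)$ and similar
notation for partial sums,
\[
\bL^2=\sum_j(\bL_{\le j}+\bL_{<j})\bL_j+\sum_jd\Gamma([L_j,L_{<j}]).
\]
We have
$\|\bL_{\le j}^*\Psi\|^2=\|\bL_{\le j}\Psi\|^2+\tr\gamma[L_{\le j},L_{\le j}^*]\le b^2+s_j^2$,
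and the same bound holds for $\bL_{<j}$. So the expectation of the first sum is at most
$2b^2+2\sum b_js_j$ in absolute value.

Among the products $L_i^\pm L_j^\pm$ and $L_i^\pm L_j^\mp$, only $L_i^-L_j^+$ can be
non-zero, and $\chi_{-0}S\chi_{0+}=\sum_{i,j}L_i^-SL_j^+$. For $S'=1$ or $S'=S$ the
operator $L_i^-S'L_j^+$ has trace zero. Therefore
\[
|\tr\gamma L_{\le j}^-S'L_j^+|\le s_jb_j,\qquad
|\tr\gamma L_j^-S'L_{<j}^+|=|\tr(1-\gamma)L_j^-S'L_{<j}^+|\le b_js_j,
\]
and the first bound also holds with $L_{<j}^-$. This controls the remaining terms.
$\triangle$

\bigskip
Both $L_j^+$ and $(L_j^-)^*$ have the form $X\chi\Theta$ with
$(X,\Theta)=(X_j^\pm,\Theta_j^\pm)$, and $\Theta X=0$. Their contribution to $b_j$ is a
seminorm of $X\chi\Theta$, so it can be estimated term by term in sums and integrals.

\begin{lem} Let $Y_1=XY_1$ be Hilbert--Schmidt and let $Y_2=Y_2\Theta$ be bounded. A term
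$Y_1Y_2$ in a decomposition of $X\chi\Theta$ contributes at most
$2\|Y_1\|_2\|Y_2G^{1/2}\|_2$ to $b_j$.
\end{lem}
{\bf Proof.} Let $a^*$, $a$ be the fermionic creation and annihilation operators, and let
$(e_k)$ be an orthonormal basis. Recall that $\|a^*(u)\|=\|a(u)\|=\|u\|$,
$\|a(u)\Psi\|=\|\gamma^{1/2}u\|$ and $\|a^*(u)\Psi\|=\|(1-\gamma)^{1/2}u\|$.
For the sign $+$ we use
\[
d\Gamma(Y_1Y_2)=\sum_ka^*(Y_1e_k)\,a(Y_2^*e_k),\qquad \Theta\gamma\Theta=\Theta G\Theta .
\]
For the sign $-$ we use $Y_2Y_1=0$ to write
\[
d\Gamma(Y_2^*Y_1^*)=-\sum_ka(Y_1e_k)\,a^*(Y_2^*e_k),\qquad
\Theta(1-\gamma)\Theta=\Theta G\Theta .
\]
In both cases we apply the Cauchy--Schwarz inequality in $k$. The same bound for the
Hilbert--Schmidt norms in $b_j$ is immediate. $\triangle$

\section{Proof of Proposition 2.3}

In this section $C$ is independent of $\e$. By (2.5), for every $\la>0$,
\[
\tr(1-\Pi(\la))G\le\min\{2Z,T/\la\}\le(2ZT/\la)^{1/2}. \tag{5.1}
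\]

\sub{5.1 Large balls and distant balls}
For $r\ge\e\ell(z)$ we use Lemma 4.1(a). Its first term is estimated in Lemma 3.4(b).
Since $\ell\le2r/\e$ on $B$, the integral of the second term is at most
$C_\e\int\rho_G/\ell$. The region $|x|\ge1$ gives at most $2Z$ in the last integral. On
$\Omega_n$ we take $\Pi=\Pi(p/\ell)$ and use $G\le2\Pi+2(1-\Pi)G(1-\Pi)$. By (3.1) and
(5.1),
\[
\int_{\Omega_n}\rho_G/\ell\le Cp^2\ell+C(ZT)^{1/2}(p\ell)^{-1/2}.
\]
By (2.1) and (2.3), these balls contribute at least $-C_\e(Z\log Z+(ZT)^{1/2})$ to (2.8).

For $|z|>1$ and $r<\e$ we have $\tr P\chi\le Cr^3$. By Lemma 4.1(b) these balls contribute
at least $-CZ\int_0^1r\,dr$.

\sub{5.2 Estimates of $b_j$ and $s_j$}
From now on $|z|\le1$ and $r<\e\ell(z)$, and all integrals $d\nu$ are over this set. We
apply Lemma 4.2 with
\[
\eta\le2^{j_0}<2\eta,\qquad p^2\le2^J<2p^2,\qquad \delta=\min\{1,pr\}^{3/2}.
\]
By Lemma 2.1(c), $m\le C(pr)^3$, hence $\bar m\le C\delta$. Set
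\[
\sigma=p/\theta,\qquad \kappa=\min\{p/r,p^2\},\qquad a_j=2^j/\kappa,\qquad
d_j=\sigma\min\{2^j,p^2\}.
\]
Note that $\sigma\eta=p^2/\ell$, $\kappa\ge p/\ell\ge\eta$, and $d_j\ge p$ for $j>j_0$.
By (3.1) for $j\le J$ and by Lemma 2.1(c) for $j>J$,
\[
\rho_{X_j^\pm}\le Cd_j\qquad\text{on }B(z,2r). \tag{5.2}
\]

We next introduce measures which do not depend on the ball. For $j\in\mathbb Z$ let
$G_j=\Theta_j^+G\Theta_j^++\Theta_j^-G\Theta_j^-$ and
\[
G_j'=2^j\int_0^\infty e^{2^{j-2}t}\,e^{-t(|A|-2^{j-2})}G_j\,e^{-t(|A|-2^{j-2})}\,dt .
\]
Then $\tr G_j'\le4\tr G_j$. Let $\tau_j$ be the measure with density
$2^j(\rho_{G_j}+\rho_{G_j'})$ and let $\tau=\sum_j\tau_j$. By (2.5), $\tau(\R^3)\le10T$.

\begin{lem} For $j>j_0$,
\[
b_j\le C\bigl(r^3\sigma\,\tau_j(B)\min\{1,1/a_j\}\bigr)^{1/2}+b_j',\qquad
s_j^2\le Cr^3\sigma\kappa\min\{1,a_j\}, \tag{5.3}
\]
where $b'=\sum_jb_j'$ vanishes for $r\le1/p$ and satisfies $b'\le Cr^2T^{1/2}$.
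\end{lem}
{\bf Proof.} Lemma 4.3 with $Y_1=X\chi$ and $Y_2=\1_B\Theta$ gives
$b_j^2\le Cr^3d_j2^{-j}\tau_j(B)$. This is the first estimate, with $b_j'=0$, if
$r\le1/p$ or $a_j\le1$.

Suppose that $r>1/p$ and $2^j>p/r$. Then $2^j>10\eta$, so $2^{j-2}\ge2^{j_0}$. Thus
$A_j=\pm A-2^{j-2}$ is non-positive on the range of $X=X_j^\pm$, and
$A_j=|A|-2^{j-2}\ge2^{j-2}$ on the range of $\Theta=\Theta_j^\pm$. Consequently
\[
X\chi\Theta=\int_0^\infty Xe^{tA_j}[\chi,A_j]e^{-tA_j}\Theta\,dt,\qquad
\pm[\chi,A_j]=\tfrac12[\Delta,\chi]\1_B-[\chi,K].
\]
By (5.2) and Lemma 3.2, $\|[\Delta,\chi]X\|_2^2\le Cp^2rd_j$. The Cauchy--Schwarz
inequality in $t$ gives
\[
\int_0^\infty\|\1_Be^{-tA_j}\Theta G^{1/2}\|_2\,dt\le C2^{-j}(\tr\1_BG_j')^{1/2}.
\]
By Lemma 4.3 the differential part of the commutator contributes at most
$Ca_j^{-1}(r^3\sigma\tau_j(B))^{1/2}$ to $b_j$.

Since $|\chi(x)-\chi(y)|\le C|x-y|/r$, we have
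$\|[\chi,K]\|_2^2\le Cr^{-2}\int_B\rho\le Cp^3r$. So the other part contributes at most
$b_j'=C(p^3r)^{1/2}2^{-3j/2}T^{1/2}$. Summing over $2^j>p/r$ gives $b'\le Cr^2T^{1/2}$.

Finally, (5.2) gives $s_j^2\le Cr^3\sum_{i\le j}d_i\le Cr^3\sigma2^j$. Also
\[
s_j^2\le\|L\|_2^2\le\|R_\chi\|_2^2+2\|\chi\Pi_0\|_2^2\le Cr^3p\kappa .
\]
Here we used (3.1), the bound $\|R_\chi\|_2^2\le C(pr)^2$ from Lemma 3.3, and
$\|R_\chi\|_2^2\le\int_B\rho\le C(pr)^3$. Since $p\le\sigma$, the proof is complete.
$\triangle$

\sub{5.3 Integration over the small balls}
We integrate the four terms of (4.1). Whenever $\tau_j(B)$ appears we integrate first in
$z$. This produces a factor $r^3$, and the weights at $z$ are replaced by the comparable
weights at the point $x$ of the measure $\tau_j(dx)$.

\smallskip
{\it The term $\|\chi_{00}\|_2^2$.} Where $p\ell\ge C_0$, Proposition 3.1 gives
\[
\|\chi_{00}\|_2^2\le\|\chi_{00}\|\,\tr\chi\Pi_0\le
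C\theta^{2/3}p^2\ell^{-2}r^4\min\{1,pr\}^2 .
\]
By (2.3) the integral is at most $C\sum_n\theta^{2/3}p^2\ell\log(2p\ell)\le CZ\log Z$.
Where $p\ell<C_0$ we use $\|\chi_{00}\|_2^2\le m^2\le C(pr)^6$. The integral is then at
most $C\int p^4dz$, taken over $\{|z|\le C_0^2/Z\}\cup\{1/C_0\le|z|\le1\}$, which is $O(Z)$.

\smallskip
{\it The term $\delta\cN$.} For $z\in\Omega_n$ the index $j_0$ takes a bounded number of
values, and $\int_0^\infty\delta r^{-2}dr\le Cp$. By (5.1) and (2.1), $\Omega_n$
contributes at most
\[
Cp\min\{Z,T/\eta\}\le C\min\{pZ,\ell^{1/2}T\}.
\]
We use the second bound for $2^{-n}\le\e^2$ and the first one for the other $n$. The sum
is at most $C\e T+C_\e Z$.

\smallskip
{\it The term $\delta^{-1}b^2$.} We have
$\sum_{j>j_0}\min\{1,1/a_j\}\le C\log(2\kappa/\eta)\le C(\kappa/\eta)^{1/2}$. Hence
\[
b^2\le Cr^3\sigma(\kappa/\eta)^{1/2}\tau(B)+2b'^2 .
\]
Considering $r\ge1/p$ and $r\le1/p$ separately, and using $1/p\le\ell$, we find
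\[
\delta^{-1}(\kappa/\eta)^{1/2}r\le\theta^{-1/2}\ell^{3/2}r^{-1/2}.
\]
So the first part contributes at most
\[
C\int\tau(dx)\,\sigma\theta^{-1/2}\ell^{3/2}\int_0^{2\e\ell}r^{-1/2}dr
\le C\e^{1/2}\int\theta^{3/2}\,\tau(dx)\le C\e^{1/2}T,
\]
where we used $p\ell^2=\theta^3$. Since $p\ell\le1/|z|$, the second part contributes at most
\[
CT\int_{|z|\le1}\log_+(\e p\ell)\,dz\le C\e^3T .
\]

\smallskip
{\it The term $\sum b_js_j$.} Let $\omega_j=\min\{a_j,1/a_j\}^{1/2}$ and
$\delta_1=\min\{1,pr\}^{1/2}$. Then $\sum_j\omega_j\le C$, and
$\int_0^\infty\delta_1\omega_j\,dr/r\le C$ for each $j$. By (5.3),
\begin{align*}
\sum_jb_js_j&\le C\sum_j\omega_j\,r^3\sigma\kappa^{1/2}\tau_j(B)^{1/2}
+Cb'(r^3\sigma\kappa)^{1/2}\\
&\le C\e\sum_j\omega_j\delta_1r\,\tau_j(B)+C\e^{-1}\delta_1^{-1}r^5\sigma^2\kappa
+Cb'(r^3\sigma\kappa)^{1/2}.
\end{align*}
The first term integrates to at most $C\e T$. Since
$\int_0^\ell\delta_1^{-1}\kappa\,dr\le Cp\log(2p\ell)$, the second integrates to at most
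\[
C_\e\sum_n\ell^3\sigma^2p\log(2p\ell)=C_\e\sum_np^2\ell\,\theta\log(2p\ell)\le C_\e Z\log Z .
\]
The third vanishes for $r\le1/p$ and is at most $Cr^3\sigma T^{1/2}$. Its integral is at most
\[
CT^{1/2}\sum_n\ell^3\sigma p=CT^{1/2}\sum_np\ell\,\theta^2\le CZ^{1/3}T^{1/2}.
\]
This completes the proof of Proposition 2.3, and hence of Theorem 1.2. $\triangle$

\section{End of the proof of Theorem 1.1}

Let $\mathcal H_2$ be the space of states obtained from $\Psi_0$ by exciting exactly two
electrons. We identify it unitarily with the space of kernels
$\Phi(x_1,y_1;x_2,y_2)\in\mathcal K\otimes\mathcal K$ which are antisymmetric in the
particle variables $x_1,x_2$ and in the hole variables $y_1,y_2$ (spins included). Let
$\mathcal A$ be the orthogonal projector onto this space. Then $d\Gamma(Y)^2\Psi_0$
corresponds to $2\mathcal A(Y\otimes Y)$ for $Y\in\mathcal K$. The operator
$\mathbf T=d\Gamma(A)-\tr AP$ corresponds to $\cL\otimes1+1\otimes\cL$, which commutes
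with $\mathcal A$.

We will show

\begin{prop} There is $\Phi\in\mathcal H_2$ in the form domain of $H$ such that
\[
\|\Phi\|\le C,\qquad \langle\Phi,\mathbf T\Phi\rangle\le CZ\log Z,\qquad
\Re\langle\Phi,H\Psi_0\rangle\ge cZ\log Z .
\]
\end{prop}

\begin{lem} For every $\Phi\in\mathcal H_2$ in the form domain of $H$,
\[
\langle\Phi,(H-E_\HF(Z))\Phi\rangle\le2\langle\Phi,\mathbf T\Phi\rangle+CZ\log Z\,\|\Phi\|^2 .
\]
\end{lem}

These two statements give the first inequality in (1.6). Indeed, $\Psi=\Psi_0-t\Phi$ with
$0<t\le1$ satisfies $\|\Psi\|\le C$ and
\[
\langle\Psi,(H-E_\HF(Z))\Psi\rangle\le(-2ct+Ct^2)Z\log Z,
\]
and we fix $t$ small.

\bigskip
{\bf Proof of Lemma 6.2.} Let $\|\Phi\|=1$. We apply Lemma 2.2 to $\Phi$, for which
$T=\langle\Phi,\mathbf T\Phi\rangle$ and $\gamma$ commutes with $P$. Write
$F=\bR+\bR^*+\bD_0$, where $\bR=d\Gamma(R_\chi)$ and
$\bD_0=d\Gamma(Q\chi Q+P\chi P)-\tr P\chi$. The three terms change the number of excited
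electrons by $1$, $-1$ and $0$. Hence (2.6) becomes
\[
w=2\|\bR^*\Phi\|^2+\|\bD_0\Phi\|^2-\tr\gamma(Q\chi Q)^2-\tr(1-\gamma)(P\chi P)^2 .
\]
On $\mathcal H_2$ the operator $\bD_0$ is the compression of
$\chi(x_1)+\chi(x_2)-\chi(y_1)-\chi(y_2)$. The two traces cancel the four squares in
$\bD_0^2$, and the particle--hole products give non-positive terms. Thus
\[
\tfrac12\int w\,d\nu\le\int\|\bR^*\Phi\|^2d\nu
+\bigl\langle\Phi,(|x_1-x_2|^{-1}+|y_1-y_2|^{-1})\Phi\bigr\rangle . \tag{6.1}
\]
By Lemma 2.1, $-\Delta\le C(|A|+Z^2)$. By Hardy's inequality the last term of (6.1) is at
most $C(T+Z^2)^{1/2}\le T+CZ$.

For $Y\in\mathcal K$, (2.4) and Lemma 3.4(a) give
\[
\int|\langle R_\chi,Y\rangle|^2d\nu=\iint\frac{\overline{\rho_Y(x)}\rho_Y(y)}{|x-y|}\,dx\,dy
=4\pi\sup_{f\in C_0^\infty}\frac{|\langle R_f,Y\rangle|^2}{\|\n f\|^2}\le CZ\log Z\,\|Y\|_2^2 .
\tag{6.2}
\]
Since $\|\bR^*\Phi\|=2\|(\langle R_\chi|\otimes1)\Phi\|$, the first term on the right of
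(6.1) is at most $CZ\log Z$. $\triangle$

\bigskip
To construct $\Phi$ we set $\ell_0=Z^{-1/3}$ and $p_0=Z^{2/3}$. By Lemma 2.1(c) there is
a function $\zeta_\circ\in C_0^\infty(\R^3\setminus\{0\})$, $0\le\zeta_\circ\le1$,
independent of $Z$, such that $\zeta(x)=\zeta_\circ(x/\ell_0)$ satisfies
$\int\zeta^2\rho\ge Z/2$. Let $\Omega$ be the dilate by $\ell_0$ of a compact annulus in
$\R^3\setminus\{0\}$ containing a neighbourhood of the support of $\zeta_\circ$. Near
$\Omega$ the weights $\ell$ and $p$ are comparable to $\ell_0$ and $p_0$. For
$k\in\mathbb Z^3$ let $g_k=\zeta e^{ik\cdot x/\ell_0}$. The next lemma rests on an
uncertainty inequality of the kind used in [21].

\begin{lem} There is a constant $k_0\ge1$ such that $\|[g_k,P]\|_2^2\ge c|k|Z^{2/3}$ for
$k_0\le|k|\le Z^{1/10}$.
\end{lem}
{\bf Proof.} Let $\xi=k/\ell_0$ and $a=\e_0p_0^{-1}k/|k|$, where $\e_0>0$ is a small
constant. Let $Uu=u(\cdot+a)$ and $Y=\bar g_kU$. We first show that
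\[
\|[Y,P]\|_2^2\le C|k|Z^{2/3}. \tag{6.3}
\]
Put $\la_0=p_0|\xi|=Z|k|$ and $X=P\Pi(\la)$ with $\la\ge\la_0$. By (3.9) and Lemma 3.2,
\[
\|\1_\Omega X\|_2+p_0^{-1}\|\1_\Omega\n X\|_2\le CZ^{-1/6}\la^{1/2}.
\]
We have $[A,Y]=-\frac12[\Delta,\bar g_k]U-\bar g_k[W,U]-[K,Y]$. By Lemma 2.1,
$|W(x+a)-W(x)|\le CZ$ on the support of $\zeta$, and
$\|[K,Y]\|_2\le2\|\1_\Omega K\|_2\le CZ^{7/6}$. Therefore
$\|[A,Y]X\|_2\le C\la_0Z^{-1/6}\la^{1/2}$.

For $X'=P\1(\la/2<|A|\le\la)$ we have $Q[A,Y]X'=\cL(QYX')$, so that
\[
\|QYX'\|_2\le2\la^{-1}\|[A,Y]X'\|_2\le C\la_0Z^{-1/6}\la^{-1/2}.
\]
Summing over $\la=2^i\la_0$ with $i\ge1$, and adding $\|YP\Pi(\la_0)\|_2$, we get
$\|QYP\|_2\le CZ^{-1/6}\la_0^{1/2}$. The operator $Y^*=g_k(\cdot-a)U^*$ has the same form,
so (6.3) follows.

On the other hand $[g_k,Y]=\zeta\,(\zeta-e^{i\xi\cdot a}\zeta(\cdot+a))U$, hence
\[
\tr P[g_k,Y]=(1-e^{i\xi\cdot a})\tr P\zeta^2U+O(\e_0Z^{2/3}).
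\]
By Lemma 2.1(a), $\|(U-1)P\|_2\le|a|\|\n P\|_2\le C\e_0Z^{1/2}$. So
$|\tr P\zeta^2U|\ge Z/4$ if $\e_0$ is small. Since $\xi\cdot a=\e_0|k|Z^{-1/3}\le1$, we obtain
$|\tr P[g_k,Y]|\ge c|k|Z^{2/3}$ for $|k|\ge k_0$ with $k_0$ large. Finally
\[
|\tr P[g_k,Y]|=|\tr Pg_kQY-\tr PYQg_k|\le\|[g_k,P]\|_2\|[Y,P]\|_2,
\]
and we conclude by (6.3). $\triangle$

\bigskip
{\bf Proof of Proposition 6.1.} Let $k_0\le|k|\le Z^{1/10}$. By Lemma 6.3 we can choose
$f_k$ among the real and imaginary parts of $g_k$ so that $Y_k=R_{f_k}$ satisfies
$\|Y_k\|_2^2\ge c|k|Z^{2/3}$. We have $\|\n f_k\|^2\le C|k|^2\ell_0$, and Lemma 3.3 gives
$\|Y_k\|_2^2\le C|k|Z^{2/3}$. Define
\[
\Phi=\sum_{k_0\le|k|\le Z^{1/10}}u_k\,d\Gamma(Y_k)^2\Psi_0,\qquad u_k=Z^{-2/3}|k|^{-3}.
\]
This vector is in the form domain, since the orbitals belong to $H^2$.

The component of $H\Psi_0$ in $\mathcal H_2$ is $\frac12\int d\Gamma(R_\chi)^2\Psi_0\,d\nu$.
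Hence for $Y=Y_k$
\[
\langle d\Gamma(Y)^2\Psi_0,H\Psi_0\rangle=\int\bigl((\tr Y^*\chi)^2-\tr Y^*\chi Y^*\chi\bigr)d\nu .
\tag{6.4}
\]
The number $\tr Y^*\chi$ is real, because $Y=f_kP-Pf_kP$. By the identities in (6.2), the
first term of (6.4) is at least $4\pi\|Y_k\|_2^4/\|\n f_k\|^2\ge cZ^{5/3}$.

For the second term we use $|Y(x,y)|^2\le4\rho(x)\rho(y)$ and
$\int\rho^2\le CZ^3\log Z$, which follows from Lemma 2.1(c). Splitting the integral at
$|x-y|=Z^{-3/4}$, we bound this term in absolute value by
\[
\iint\frac{|Y(x,y)|^2}{|x-y|}\,dx\,dy\le Z^{3/4}\|Y\|_2^2+CZ^{-3/2}\int\rho^2=o(Z^{5/3}),
\]
uniformly for $|k|\le Z^{1/10}$. Thus
$\Re\langle\Phi,H\Psi_0\rangle\ge cZ\sum|k|^{-3}\ge cZ\log Z$.

To prove the upper bounds we group the indices $k$ into the sets
$\Lambda_n=\{2^n\le|k|<2^{n+1}\}$, which have $O(2^{3n})$ elements. For real coefficients
$(c_k)_{k\in\Lambda_n}$ with $\sum c_k^2=1$, Parseval's identity shows that
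$f=\sum c_kf_k$ satisfies $\|f\|^2\le C\ell_0^3$ and $\|\n f\|^2\le C2^{2n}\ell_0$. By
Lemma 3.3,
\[
\|R_f\|_2^2\le C2^nZ^{2/3},\qquad \langle R_f,\cL R_f\rangle\le C2^{2n}Z^{5/3}.
\]
The same bounds follow for complex coefficients. Therefore the
$\Lambda_n\times\Lambda_{n'}$ blocks of the non-negative matrices
\[
M^0_{kk'}=\langle Y_k,Y_{k'}\rangle,\qquad M^1_{kk'}=\langle Y_k,\cL Y_{k'}\rangle
\]
have norms at most $C2^{(n+n')/2}Z^{2/3}$ and $C2^{n+n'}Z^{5/3}$ respectively. Their ranks
are $O(2^{3\min\{n,n'\}})$. Estimating their Hilbert--Schmidt norms accordingly, we obtain
\begin{align*}
\langle\Phi,\mathbf T\Phi\rangle&\le8\sum_{k,k'}u_ku_{k'}|M^0_{kk'}||M^1_{kk'}|
\le CZ\sum_{n,n'}2^{-3|n-n'|/2}\le CZ\log Z,\\
\|\Phi\|^2&\le4\sum_{k,k'}u_ku_{k'}|M^0_{kk'}|^2
\le C\sum_{n,n'}2^{-3|n-n'|/2}\,2^{-(n+n')/2}\le C.\quad\triangle
\end{align*}

\section{Appendix}

{\bf Proof of Lemma 2.1.} We use three published results.

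\smallskip
-- The Lieb--Thirring inequality [18]: $\int\rho^{5/3}\le C\tr(-\Delta P)$.

-- The properties of the neutral Thomas--Fermi potential [17]: it has the form
$\f^{\rm TF}(x)=Z^{4/3}\f_1(Z^{1/3}x)$, where $\f_1$ lies between two positive multiples
of $\min\{|x|^{-1},|x|^{-4}\}$.

-- The potential estimate of [23, Theorem 1.4]: there are universal constants
$\e_1,C>0$ such that every Hartree--Fock minimizer of a neutral atom satisfies
\[
|\f(x)-\f^{\rm TF}(x)|\le C|x|^{-4+\e_1}+C. \tag{7.1}
\]
We may assume that $\e_1\le1$.

\smallskip
{\it The potential.} The sum of the $Z$ lowest eigenvalues of $-\frac14\Delta-Z/|x|$ is at
least $-CZ^{7/3}$. The repulsion is non-negative and $E_\HF(Z)\le0$. Hence
$\tr(-\Delta P)\le CZ^{7/3}$ and $\int\rho^{5/3}\le CZ^{7/3}$. Splitting the convolution at
distance $Z^{-1/3}$ gives $V\le CZ^{4/3}$. Thus $Z/(2|x|)\le\f\le Z/|x|$ for
$|x|\le cZ^{-1/3}$. Using (7.1) for larger $|x|$, we find
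\[
|\f|\le Cp^2\quad\text{for }|x|\ge1/Z,\qquad \f\ge cp^2\quad\text{for }1/Z\le|x|\le c.
\tag{7.2}
\]
By Newton's theorem and neutrality, the mean of $\f$ over the sphere $|x|=t$ equals
$\int_{|y|>t}(t^{-1}-|y|^{-1})\rho(y)\,dy$. So (7.2) gives $\int_{|y|>t}\rho\le Ct^{-3}$
for $Z^{-1/3}\le t\le1$, and this bound is trivial for smaller $t$. It also gives
$\int_{|y|>t_0}\rho\ge c$ for a fixed small $t_0>0$.

\smallskip
{\it The density.} The number $M=\max\{1,\sup\rho/p^3\}$ is finite, because the orbitals
belong to $H^2$ and $p\ge1$. In $K=\int\chi P\chi\,d\nu$ the radii $r\ge r_0$ give an
operator of norm at most $C/r_0$. The other radii give a kernel bounded by
$(\rho(y)\rho(y'))^{1/2}|y-y'|^{-1}$ and supported in $|y-y'|\le2r_0$. We take
$r_0=M^{-1/3}/(8p(x))$, and then $r_0=M^{-1/3}/Z$. Schur's test gives
\[
\|K\1_{B(x,\ell/4)}\|\le CM^{1/3}p(x),\qquad \|K\|\le CM^{1/3}Z. \tag{7.3}
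\]
Let $A_0=-\frac12\Delta-\f-K$ and $\la\ge p(x)^2$. We claim that every unit vector $u$ in
the range of $\1(A_0\le\la)$ satisfies
\[
|u(x)|\le CM^{1/3}\la^{3/4}. \tag{7.4}
\]
If $|x|\le4/Z$, then $\la\ge Z^2/4$. Since $A_0\ge-Z^2/2-\|K\|$ and
$\|\f u\|\le2Z\|\n u\|+CZ^{4/3}$, we get $\|\Delta u\|\le CM^{1/3}\la$. Then (7.4) follows
from $\|u\|_\infty\le C\|\Delta u\|^{3/4}\|u\|^{1/4}$.

If $|x|>4/Z$, let $\zeta\in C_0^\infty(B(x,\ell/4))$ be a cut-off at scale $\ell$ equal to
$1$ on $B(x,\ell/8)$. Let $g_t$ be the kernel of $e^{t\Delta/2}$ centred at $x$,
multiplied by a unit vector of $\mathbb C^2$. Then $\|g_t\|\le Ct^{-3/4}$ and
$\|[\Delta,\zeta]g_t\|\le C\ell^{-2}t^{-3/4}$. Moreover
\[
\frac d{dt}\langle\zeta g_t,e^{tA_0}u\rangle=
-\bigl\langle(\f+K)\zeta g_t+\tfrac12[\Delta,\zeta]g_t,\ e^{tA_0}u\bigr\rangle,
\]
and $\|e^{tA_0}u\|\le3$ for $0\le t\le1/\la$. Integrating over this interval and using
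(7.2) and (7.3), we obtain
\[
|u(x)|\le C\la^{3/4}+C(p^2+M^{1/3}p+\ell^{-2})\la^{-1/4},
\]
which proves (7.4).

The density of $\1(A_0\le\la)$ at $x$ is therefore at most $CM^{2/3}\la^{3/2}$. Taking
$\la=p(x)^2$ gives $M\le CM^{2/3}$, hence $M\le C$. Since $\mu\le0$, this proves (c) and
the first two bounds of (d). To obtain (2.2) we use $|P(x,y)|^2\le\rho(x)\rho(y)$ for
$|x-y|\le1/(2p)$, and $\int|P(x,y)|^2dy=\rho(x)$ for the rest.

\smallskip
{\it The Fermi level.} Let $0\le\zeta\le1$ be a fixed smooth function equal to $1$ for
$|y|\ge t_0$ and to $0$ for $|y|\le t_0/2$. Summing over the orbitals $u_i$ and using
(7.2) and (2.2), we get
\[
\mu\int\zeta^2\rho\ge\sum_i\Re\langle\zeta^2u_i,A_0u_i\rangle
\ge-\int\bigl(\tfrac12|\n\zeta|^2+\zeta^2\f+C\zeta^2p\bigr)\rho\ge-C .
\]
Since $\int\zeta^2\rho\ge c$, it follows that $|\mu|\le C$. So (7.2) holds for $W$ after
changing the constants.

\smallskip
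{\it The gradients.} We have $\Delta\f=-\Delta V=4\pi\rho$ away from the origin. The
interior gradient estimate on $B(x,\ell/2)$ gives
\[
|\n W|\le C(p^2/\ell+\ell p^3)\le Cp^2/\ell\qquad\text{for }|x|\ge2/Z.
\]
On $B(x,|x|/2)$ it gives $|x||\n V|\le C(Z^{4/3}+\ell^2p^3)\le CZ^{4/3}$ for
$|x|\le Z^{-1/3}$. This completes the proof of (a) and (b). $\triangle$

\begin{thebibliography}{99}
\small
\bibitem{1} V. Bach, Error bound for the Hartree--Fock energy of atoms and molecules,
Comm. Math. Phys. 147 (1992), 527--548.
\bibitem{2} V. Bach, Accuracy of mean field approximations for atoms and molecules,
Comm. Math. Phys. 155 (1993), 295--310.
\bibitem{3} N. Benedikter, P. T. Nam, M. Porta, B. Schlein, R. Seiringer, Correlation
energy of a weakly interacting Fermi gas, Invent. Math. 225 (2021), 885--979.
\bibitem{4} K. Burke, A. Cancio, T. Gould, S. Pittalis, Locality of correlation in density
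functional theory, J. Chem. Phys. 145 (2016), 054112.
\bibitem{5} E. C\'ardenas, L. Lafleche, Commutator estimates and quantitative local Weyl's
law for Schr\"odinger operators with non-smooth potentials, preprint (2025).
\bibitem{6} M. R. Christiansen, C. Hainzl, P. T. Nam, The Gell-Mann--Brueckner formula for
the correlation energy of the electron gas: a rigorous upper bound in the mean-field
regime, Comm. Math. Phys. 401 (2023), 1469--1529.
\bibitem{7} M. R. Christiansen, C. Hainzl, P. T. Nam, The correlation energy of the
electron gas in the mean-field regime, preprint (2024).
\bibitem{8} C. Fefferman, R. de la Llave, Relativistic stability of matter I,
Rev. Mat. Iberoamericana 2 (1986), 119--213.
\bibitem{9} C. Fefferman, L. A. Seco, On the Dirac and Schwinger corrections to the
ground-state energy of an atom, Adv. Math. 107 (1994), 1--185.
\bibitem{10} S. Fournais, S. Mikkelsen, An optimal semiclassical bound on commutators of
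spectral projections with position and momentum operators, Lett. Math. Phys. 110 (2020),
3343--3373.
\bibitem{11} M. Gell-Mann, K. A. Brueckner, Correlation energy of an electron gas at high
density, Phys. Rev. 106 (1957), 364--368.
\bibitem{12} E. L. Giacomelli, An optimal lower bound for the low density Fermi gas in
three dimensions, preprint (2024).
\bibitem{13} G. M. Graf, J. P. Solovej, A correlation estimate with applications to quantum
systems with Coulomb interactions, Rev. Math. Phys. 6 (1994), 977--997.
\bibitem{14} C. Hainzl, M. Porta, F. Rexze, On the correlation energy of interacting
fermionic systems in the mean-field regime, Comm. Math. Phys. 374 (2020), 485--524.
\bibitem{15} H. Kunz, R. Rueedi, Atoms and quantum dots with a large number of electrons:
the ground-state energy, Phys. Rev. A 81 (2010), 032122.
\bibitem{16} E. H. Lieb, B. Simon, The Hartree--Fock theory for Coulomb systems,
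Comm. Math. Phys. 53 (1977), 185--194.
\bibitem{17} E. H. Lieb, B. Simon, The Thomas--Fermi theory of atoms, molecules and solids,
Adv. Math. 23 (1977), 22--116.
\bibitem{18} E. H. Lieb, W. Thirring, Bound for the kinetic energy of fermions which proves
the stability of matter, Phys. Rev. Lett. 35 (1975), 687--689.
\bibitem{19} C. S. Morawetz, Time decay for the nonlinear Klein--Gordon equation,
Proc. Roy. Soc. London A 306 (1968), 291--296.
\bibitem{20} B. Perthame, L. Vega, Morrey--Campanato estimates for Helmholtz equations,
J. Funct. Anal. 164 (1999), 340--355.
\bibitem{21} L. Pitaevskii, S. Stringari, Uncertainty principle, quantum fluctuations, and
broken symmetries, J. Low Temp. Phys. 85 (1991), 377--388.
\bibitem{22} H. F. Smith, Sharp $L^2$--$L^q$ bounds on spectral projectors for low
regularity metrics, Math. Res. Lett. 13 (2006), 967--974.
\bibitem{23} J. P. Solovej, The ionization conjecture in Hartree--Fock theory,
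Ann. of Math. 158 (2003), 509--576.
\bibitem{24} L. Zielinski, Sharp semiclassical estimates for the number of eigenvalues
below a degenerate critical level, arXiv preprint (February 2007).
\end{thebibliography}

\end{document}
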